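# The Berry–Shukla problem and the Widom–Dyson constant for every β

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the partition function of the bulk log-gas perturbed by a pole or by a gap, at every inverse temperature β>0 and including the constant term. For the pole, this gives the exact asymptotics of the tail of Tuck's function, which Berry and Shukla asked about. For the GUE the tail is C q^{-13/12} exp(−27q²/16), with C explicit. For the gap, it gives the Widom–Dyson constant for all β. This solves an open problem of Valkó and Virág and proves a conjecture of Forrester.

## 1. Introduction

### What was known

For real points x_j put

$$A=\sum x_j^{-1},\qquad B=\sum x_j^{-2},\qquad Q=A^2/B .$$

Tuck observed that large values of Q are very rare for the Riemann zeros. Berry and Shukla [BS] asked for the large-N law of Q in the GUE, and in particular for its decay. They solved the Poisson case, where the decay is exponential. For the GUE they had only small-N computations and simulations.

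To attack this problem, Mezzadri and Mo [MM] studied the GUE average E_N(z,t)=E exp(tA−z²B/2). They found leading terms, up to an undetermined factor. Brightmore, Mezzadri and Mo [BMM] described its double scaling limit through Painlevé III. The existence of a limit law for Q follows from later work on characteristic polynomials [CHNNR, VV3]. To my knowledge, not even the leading order of its tail was known.

The other basic way to expel points from the bulk is to impose a gap. Valkó and Virág [VV2] proved a corrected form of Dyson's 1962 prediction for the probability of a large gap, for all β. Their formula has an undetermined multiplicative constant, and they posed its evaluation as an open problem. It was known for β=2 [K, E1, DIKZ] and for β=1,4 [E2]. Forrester [F] conjectured the general value.

### Results

Throughout, κ=β/2 and γ=(κ+κ^{-1}−3)/4. With γ_E denoting Euler's constant, let

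$$\chi=\kappa\big(\tfrac1{12}-\zeta'(-1)\big)+\frac{\gamma_E}{12\kappa}-\frac{\log2\pi}4-\frac{\log\kappa}2+\sum_{j\ge1}\Big[\log\frac{\Gamma(1+j\kappa)}{\sqrt{2\pi j\kappa}\,(j\kappa/e)^{j\kappa}}-\frac1{12j\kappa}\Big].$$

For β=2 we have χ=ζ′(−1). For 1/3<s≤1 define

$$J=\sqrt{3(1+s)(3s-1)},\qquad r=\frac{3s+1-J}2,\qquad \sigma=\frac{3\big((3s-1)J+3-9s^2\big)}{4s^2}.$$

From now on A, B and Q refer to the Sine_β process of intensity 1/π. The sum A is the limit in probability of Σ y²/(x_j(x_j²+y²)) as y→∞.

**Theorem 1 (Berry–Shukla problem).** *Let β>0. The statistic Q_N of the Gaussian β-ensemble converges to Q in law and with all moments. As q→∞,*

$$P(Q>q)\sim C_\beta\,q^{\gamma/3-1}\exp\Big(-\frac{27}{32}\beta q^2+\frac34(\kappa-1)\sigma q\Big).$$

*Here s=1/√2, so that σ≈1.7807, and*

$$C_\beta=\frac{8}{3\sqrt{\pi\beta}}\Big(\frac9{\sqrt8}\Big)^{\gamma/3}\exp\Big(\chi+\frac{(\kappa-1)^2}{\kappa}\big[n_1^2+4n_1n_2+n_2^2-\log(6sr(1-r))\big]\Big),$$

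*with n₁=−(1−s)(1+r) and n₂=(1−(3s−1)r)/2.*

For the GUE, P(Q>q) ∼ C₂ q^{-13/12}e^{-27q²/16} with C₂≈0.819.

**Theorem 2 (pole).** *Let Z(L,τ)=E exp(β(3τL²A−L³B)) and s=(1+τ²)^{-1/2}. As L→∞, uniformly on compact subsets of {τ²<8},*

$$\begin{aligned}\log Z(L,\tau)={}&\beta L^2\Big(-\frac98+\frac94\tau^2+\frac38\tau^4\Big)+(\kappa-1)\sigma L+\frac\gamma3\log\frac{3L}{2s^3}\\&-\frac{(\kappa-1)^2}{\kappa}\log\big(6sr(1-r)\big)+\chi+O(1/L).\end{aligned}$$

For β=2, Z(L,τ) is the limit of E_N(z,t) with Nz²=4L³ and √N t=6τL². The terms in L² and τ²L² agree with [MM].

**Theorem 3 (Widom–Dyson constant).** *Let β>0, 0<α<π and L=N sin(α/2). Let P_N(α) be the probability that the circular β-ensemble with N points has no point in (−α,α). Then, uniformly for L≥L₀(β),*

$$\log P_N(\alpha)=\kappa N^2\log\cos\frac\alpha2+(\kappa-1)N\log\frac{1+\sin(\alpha/2)}{\cos(\alpha/2)}+\gamma\log L+c_\beta+O(1/L),$$

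*where*

$$c_\beta=3\chi+\Big(\frac94-\frac{13}{12}(\kappa+\kappa^{-1})\Big)\log2 .$$

*In particular,*

$$\log P(\mathrm{Sine}_\beta\cap(-L,L)=\emptyset)=-\tfrac12\kappa L^2+(\kappa-1)L+\gamma\log L+c_\beta+O(1/L).$$

The constant of [VV2] is therefore 4^{-γ}e^{c_β}. At β=1,2,4 this gives the known values 2^{13/24}e^{3ζ′(−1)/2}, 2^{7/12}e^{3ζ′(−1)} and 2^{-13/12}e^{3ζ′(−1)/2}. In the notation of [F], χ=½log 2π−log ρ₂(1,2/β).

### Method and cited inputs

Loop equations give expansions of β-ensemble partition functions on macroscopic scales [J, BG]. We need errors O(1/L) that are uniform as N/L→∞. The key is a Gaussian upper bound whose error does not depend on N (Lemma 4). It shows that whenever the partition function is roughly right at some scale, its logarithmic derivative at that scale is very accurately right. A continuity argument then carries the expansion from an exactly solvable macroscopic limit down to the microscopic scale.

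Starting from a solvable limit is the strategy of [DIKZ] at β=2. The form of the constant-order term in (12) is familiar from the physics literature [WZ, CE].

The circular ensemble CβE has density proportional to ∏|e^{iθ_i}−e^{iθ_j}|^β, and we put x_j=N tan(θ_j/2). The Gaussian ensemble GβE has density proportional to ∏|x_i−x_j|^β exp(−βΣx_j²/4N). In both cases let G_N(y)=Σ(x_j−iy)^{-1}. For real g on the circle, write ‖g‖²=Σ_{k≥1}k|ĝ_k|².

We use the Dyson, Mehta and Selberg integrals and the following four results.

* **(F1)** [KN; see CN, §1.2]. Let α_k, k≥0, be independent and rotation invariant, with |α_k|² distributed as Beta(1,κ(k+1)). Let P_k be the orthogonal polynomials with these Verblunsky coefficients, and let 𝔅_k=zP_k/P_k^* be the associated Blaschke products. If φ is an independent uniform angle, the solutions of 𝔅_{N−1}(e^{iθ})=e^{iφ} form a CβE.
* **(F2)** [JM]. For a real trigonometric polynomial g, the CβE statistic Σg(θ_j)−Nĝ₀ has bounded variance and converges in law to N(0,2‖g‖²/κ).
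* **(F3)** [KS, VV1, N]. In both ensembles the point process {x_j} converges to Sine_β.
* **(F4)** [BMP, Theorem 1.1 and Remark 1.3]. For the GβE, 1≤y≤cN and t>0,

$$P\big(|G_N(y)-i|>t/y+Cy/N\big)\le Ce^{-ct^2}.\tag{1}$$

## 2. Gaussian domination

**Lemma 4.** *For every β and N, and every real continuous g of bounded variation, the CβE satisfies*

$$E\exp\sum g(\theta_j)\le\exp\big(N\hat g_0+\kappa^{-1}\|g\|^2+\tfrac12\mathrm{TV}(g)\big).$$

*Proof.* By passing to Fejér means we may assume that g is a trigonometric polynomial. We may also assume ĝ₀=0. We use the Prüfer phase martingale, as in [KS, CN].

Since P^*_{k+1}=P^*_k(1−α_k𝔅_k), we have 𝔅_{n−1}(e^{iθ})=e^{iΨ_n(θ)} for the increasing function

$$\Psi_n(\theta)=n\theta-2\sum_{k\le n-2}\operatorname{Im}\log\big(1-\alpha_k\mathfrak B_k(e^{i\theta})\big).$$

By rotation invariance of the α_k, the sequence X_n=(2π)^{-1}∫g dΨ_n is a martingale. By (F1), the n-point linear statistic is S_n=∫g d⌊(Ψ_n−φ)/2π⌋. Integration by parts gives

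$$S_n-X_n=\int\big(\{(\Psi_n-\varphi)/2\pi\}-\tfrac12\big)\,dg .$$

Hence |S_n−X_n|≤TV(g)/2 and X_n=E[S_n | (α_k)].

For convex Lipschitz F and n≥N, Jensen's inequality gives EF(X_N)≤EF(X_n)≤EF(S_n). Let n→∞ using (F2), and then let F increase to the exponential function. This gives Ee^{X_N}≤exp(‖g‖²/κ). ∎

The seminorm ‖g‖ is Möbius invariant. Lemma 4 applied to multiples of the real and imaginary parts of (x−iy)^{-1} therefore proves (1) for the CβE too.

**Lemma 5.** *In both ensembles (A_N,B_N)→(A,B) in law, and P(Q_N>q)≤Ce^{-cq²}.*

*Proof.* We have

$$A_N=\sum\frac{y^2}{x_j(x_j^2+y^2)}+\operatorname{Re}G_N(y),\qquad \sum_{|x_j|>y}x_j^{-2}\le\frac2y\operatorname{Im}G_N(y).$$

Together with (F3) and (1), these prove that A exists and that the convergence holds.

By Cauchy–Schwarz, |A_N−Re G_N|²≤B_N y Im G_N. Also B_N≥Im G_N/y. Hence Q_N≤2y|G_N(y)|²/Im G_N(y). Now use (1) with y a small multiple of q and t=y/4, noting that Q_N≤N. ∎

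This proves the first assertion of Theorem 1. For t₂>0 we have t₁A_N−t₂B_N≤t₁²Q_N/(4t₂). So the variables exp(t₁A_N−t₂B_N) are uniformly integrable, and their expectations converge.

## 3. The two models

Fix p with p²<8/9 and put s=√(1−p²) and τ=p/s. For η>0 let

$$a=\tanh\eta,\qquad b=1/\cosh\eta,\qquad L=Na,\qquad d=1-p^2b^2.$$

**All constants below are independent of N and η, and locally uniform in p.**

We use the coordinate v=(p−as cot(θ/2))/b on the circle, and put w(v)=(bv−p)²+a²s². With N_*=κN(N−1)+N, the CβE density becomes

$$\frac{2^{\kappa N(N-1)}\Gamma(1+\kappa)^N}{\pi^N\Gamma(1+\kappa N)}\,(abs)^{N_*}\prod_{i<j}|v_i-v_j|^{2\kappa}\prod_jw(v_j)^{-\kappa(N-1)-1}.\tag2$$

Let Z_η=E exp(−2κΣU(v_j)), and let E_η be expectation under the correspondingly tilted law. There are two choices of U.

* **Gap.** Here p=0, U=0 on [−1,1] and U=+∞ elsewhere. Then Z_η=P_N(α) with sin(α/2)=a. Test functions in this model are considered on [−1,1] only.
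* **Pole.** Here U=L(v²+pbv)/d. Then

$$\sum U(v_j)=u_0+\frac{L}{db^2}\big(L^2s^2B_N-(2+b^2)psLA_N\big),\qquad u_0=\frac{NLp^2(1+b^2)}{db^2}.$$

By §2, in the pole model e^{2κu₀}Z_η→Z(L,τ) as N→∞ with L fixed.

### Equilibrium measures

Let T_k be the Chebyshev polynomials. Let ω be the harmonic measure of [−1,1] seen from the zero (p+ias)/b of w:

$$\omega(dv)=\frac{a(1-pbv)\,dv}{\pi w\sqrt{1-v^2}},\qquad\int\frac{\omega(dv)}{z-v}=\frac{w'(z)}{2w(z)}+\frac{a(1-pbz)}{w(z)\sqrt{z^2-1}}.\tag3$$

It satisfies ω(T_k)=e^{-kη}T_k(p). In the gap model put ρ=Nω. In the pole model put

$$\rho=N\omega-\frac Ld\,(T_2+pbT_1)\frac{dv}{\pi\sqrt{1-v^2}}.$$

Define M(v)=b²v²−pb(2−b²/2)v+1−b²/2. Expanding both sides shows that

$$d(1-pbv)-(T_2+pbT_1)w=2(1-v^2)M .$$

So in both models ρ has mass N and density LR√(1−v²)/(πw). Here R=1/(1−v²) for the gap and R=2M/d for the pole.

Since p²<8/9, we have M≍1+b²v² on ℝ. Also w≤C(1+b²v²) on ℝ, and w≥c(1+b²v²) for |v|≥1.

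Let V=U+(N/2)log w. By (3), p.v.∫ρ(dv′)/(v−v′)=V′(v) on (−1,1). In the pole model,

$$V'(z)-\int\frac{\rho(dv)}{z-v}=H(z)\sqrt{z^2-1},\qquad H=\frac{2LM}{dw},$$

and H≥cL on ℝ.

Regard ρ as a measure on the circle and put

$$\Phi(\theta)=\int\log|e^{i\theta}-e^{i\theta'}|\,\rho(d\theta'),\qquad I(\rho)=-\rho(\Phi),\qquad\mathcal E=I(\rho)+2\rho(U).$$

In the coordinate v, Φ=∫log|v−v′|ρ(dv′)−(N/2)log w+const. Therefore

$$U=\Phi+c_0+W,\qquad 2Nc_0=\mathcal E+I(\rho),\tag4$$

where W≥0, W=0 on [−1,1], and W≥cLv² for |v|≥2. In particular, ρ minimizes I(μ)+2μ(U) among positive measures of mass N.

On (−1,1) we have Φ′=U′=O(L). For |v|>1, (3) gives |Φ′|≤CL/((1+b|v|)√(v²−1)). Hence

$$\mathrm{TV}(\Phi)\le CL\log(2/b).\tag5$$

The measure ω is the equilibrium measure of its circular arc, which has capacity bs/√d. So 𝓔=−N²log b for the gap. For the pole, use ∫log|v−v′|T_k(v′)dv′/(π√(1−v′²))=−T_k(v)/k. With I₁=(L/d)²(1/4+p²b²/2), this gives

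$$\begin{aligned}I(\rho)&=-N^2\log\frac{bs}{\sqrt d}+I_1,\\ \mathcal E&=-N^2\log\frac{bs}{\sqrt d}-I_1+\frac{2NL}d\Big[\frac12+\Big(p^2-\frac12\Big)\frac{1-a}{1+a}+p^2(1-a)\Big].\end{aligned}\tag6$$

## 4. Fluctuations, uniformly in the scale

Put ν=Σδ_{v_j}−ρ. Say that f has *order k* if |f^{(j)}(v)|≤C_j(1+|v|)^{k−j} for all j, with uniform constants. For functions with Chebyshev expansions f=Σf_kT_k and h=Σh_kT_k on [−1,1], let

$$\langle f,h\rangle=\tfrac14\sum_k kf_kh_k .$$

For a vector field ψ put K_ψ(v,v′)=(ψ(v)−ψ(v′))/(v−v′). Define

$$\Xi\psi=V'\psi-\int K_\psi(\cdot,v')\rho(dv'),\qquad \Xi_0g=vg-\frac1\pi\int_{-1}^1K_g(\cdot,v')\sqrt{1-v'^2}\,dv'.$$

Recall that Ξ₀(T_k′/k)=T_k.

### Inverting Ξ

Let f have order 2 and put g₁=π^{-1}∫K_f(·,v′)(1−v′²)^{-1/2}dv′. The map f↦g₁ sends T_k to T_k′/k. So the smooth function e=f−f₀−Ξ₀g₁ vanishes on [−1,1]. Let g_f=g₁+e/√(v²−1), where the root has the sign of v. Then g_f has order 1 and Ξ₀g_f=f−f₀.

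Set

$$\phi_f=g_f/(LR),\qquad \psi_f=w\phi_f .$$

Then ρψ_f=g_f√(1−v²)/π, and in the pole model Hψ_f=g_f. The formulas of §3 give Ξψ_f=Ξ₀g_f=f−f₀.

The function w/M has order 0, uniformly in η. Hence Lψ_f has order 1, Lwφ_f′ has order 0, and LK_{ψ_f} is bounded together with all its derivatives. Each of these bounds involves finitely many derivatives of f.

### The loop equation

The divergence of the field D=Σψ(v_j)∂_j, with ψ=wφ, with respect to the tilted law is

$$\Delta=(1-\kappa)\sum_j(w\phi')(v_j)+\kappa\sum_{i,j}K_\psi(v_i,v_j)-2\kappa\sum_j(V'\psi)(v_j).\tag7$$

Take ψ=ψ_f, which vanishes at ±1 in the gap model, and write D=D_f. The change of variables v_j↦v_j+εψ(v_j) gives E_η[FΔ+D_fF]=0 for every smooth F that grows at most polynomially along with its gradient.

Substitute Σδ_{v_j}=ρ+ν and use ρ⊗ρ(K_ψ)=2ρ(V′ψ). We obtain

$$E_\eta\big[F\,(\nu(f)-m(f)-\mathcal R_f)\big]=\frac1{2\kappa}E_\eta[D_fF],\tag8$$

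where m=(κ^{-1}−1)m₀ and

$$m_0(f)=\tfrac12\rho(w\phi_f'),\qquad\mathcal R_f=\frac{1-\kappa}{2\kappa}\nu(w\phi_f')+\tfrac12\,\nu\otimes\nu(K_{\psi_f}).$$

Since π^{-1}∫g_f h′√(1−v²)dv=2⟨f,h⟩, we have

$$m_0(f)=-\big\langle f,\log(R\sqrt{1-v^2})\big\rangle,\qquad D_f\,\nu(h)=2\langle f,h\rangle+\nu(\psi_fh').$$

The first identity uses one integration by parts.

**Proposition 6.** *Suppose L≥2, b≥N^{-3} and*

$$\log Z_\eta\ge-\kappa\mathcal E-L^{3/2}.\tag H$$

*If f and h have order 2, then all moments of ν(f) are O(1), and*

$$E_\eta\nu(f)=m(f)+O(1/L),\qquad E_\eta\,\nu(f)\nu(h)=m(f)m(h)+\kappa^{-1}\langle f,h\rangle+O(1/L).$$

*Proof.* For k≥1 we have Φ̂_k=−ρ(e^{-ikθ})/(2k). Hence

$$N\hat h_0+\kappa^{-1}\|h-2\kappa\Phi\|^2=\rho(h)+\kappa I(\rho)+\kappa^{-1}\|h\|^2.$$

Apply Lemma 4 to h−2κΦ. Our assumptions and (5) give TV(Φ)≤CL log L. With (4) and (H), we get

$$E_\eta\exp\Big(\nu(h)+2\kappa\sum W(v_j)\Big)\le\exp\big(CL^{3/2}+\kappa^{-1}\|h\|^2+\tfrac12\mathrm{TV}(h)\big).$$

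Taking h=0 shows that Σ_{|v_j|≥2}v_j² is O(L^{1/2}) in every 𝐿^q. Next take h=±L^{3/4}h₁, with h₁ supported in [−3,3] and of C¹ norm at most 1. By Möbius invariance ‖h₁‖≤C, so ν(h₁) is O(L^{3/4}) in every 𝐿^q.

Define

$$|\nu|_k=\sup\{|\nu(f)|:\ \|f\|_{C^k[-3,3]}\le1,\ |f|\le1+v^2\}.$$

Let ϑ be a smooth cutoff equal to 1 on [−2,2] and supported in (−3,3). Expanding a periodic extension of f|_{[−3,3]} in a Fourier series gives

$$|\nu|_k\le C\sum_{j\in\mathbb Z}(1+|j|)^{-k}|\nu(\vartheta e^{ijv})|+\nu\big((1-\vartheta)(1+v^2)\big).\tag9$$

Thus |ν|₃=O(L^{3/4}) in every 𝐿^q.

Suppose that |ν|_k=O(Λ) in every 𝐿^q, for some k and some Λ≥1. For f and h of order 2,

$$|\mathcal R_f|\le C(|\nu|_k+|\nu|_k^2)/L,\qquad|\nu(\psi_fh')|\le C|\nu|_k/L.$$

Take F=ν(f)^{2n−1} in (8). Hölder's inequality gives ‖ν(f)‖_{2n}≤C_n(1+Λ²/L). By homogeneity, the constant is bounded by a seminorm of f of fixed finite order. So (9) gives |ν|_{k′}=O(1+Λ²/L) for some larger k′.

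Two applications improve Λ from L^{3/4} to L^{1/2}, and then to 1. Finally, take F=1 and F=ν(h) in (8). ∎

We record one more fact about the pole model. If f is a quadratic polynomial with bounded coefficients, then g_f is linear. Moreover w−M=b²(½−s²−pbv/2). It follows that:

**(R)** LK_{ψ_f} is a bounded linear combination of the products h(v)h̃(v′), where h and h̃ are among the order 0 functions 1, 1/M and bv/M.

**Proposition 7.** *In the pole model, under the assumptions of Proposition 6, let ϕ(k)=E_η exp(iν(k₁T₁+k₂T₂)) for k∈ℝ². For every n,*

$$|\varphi(k)|\le C_n\big((1+|k|)^{-1}+L^{-1}\big)^n.\tag{10}$$

*As L→∞, the variables ν(T₁) and ν(T₂) are asymptotically independent Gaussians, with means m(T_j) and variances j/(4κ).*

*Proof.* Let 𝒜 be the class of polynomials with bounded coefficients in variables ν(h), with h of order 2. Its elements have bounded moments. Put f=(k₁T₁+k₂T₂)/|k| and e=exp(i|k|ν(f)). The class 𝒜 is stable under D_f, and it contains 𝓡_f by (R).

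Take F=Ge in (8), with G∈𝒜. Since ⟨f,f⟩≥1/4, we can solve for the term i|k|⟨f,f⟩E_η[Ge]. This gives

$$E_\eta[Ge]=|k|^{-1}E_\eta[G_1e]+L^{-1}E_\eta[G_2e],\qquad G_1,G_2\in\mathcal A.$$

Iterating n times proves (10). For G=1, equation (8) reads

$$\partial_{|k|}\varphi=\big(im(f)-|k|\langle f,f\rangle/\kappa\big)\varphi+O\big((1+|k|)/L\big).$$

Integrating along rays gives the Gaussian limit. ∎

## 5. The derivative of the free energy

In the gap model define

$$F_\eta=\kappa N^2\log b+(\kappa-1)N\eta+\gamma\log L+c_\beta.\tag{11}$$

In the pole model put

$$\lambda=\log\frac{2M\sqrt{1-v^2}}{dbs},\qquad\mathcal S=\rho(\lambda),\qquad\mathcal P=\tfrac12\langle\log M,\log M\rangle+\langle\log M,\log\sqrt{1-v^2}\rangle,$$

and define

$$F_\eta=-\kappa\mathcal E+(\kappa-1)\mathcal S+\frac{(\kappa-1)^2}\kappa\mathcal P+\frac\gamma6\log\frac{H(1)H(-1)}4+\chi.\tag{12}$$

**Proposition 8.** *Under the assumptions of Proposition 6, the derivative ∂_η(log Z_η−F_η) at fixed N is O(b²N/L²) for the gap and O(N/L²) for the pole.*

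*Proof for the gap.* Freeze the coordinate v. As η increases, the walls ±1 move inward with speed 1/a. The field ψ=vw satisfies ψ(±1)=±1. So ∂_η log Z_η=−E_ηΔ/a, and (7) simplifies to

$$\Delta=\kappa N^2a^2+\kappa b^2\Big(\sum v_j\Big)^2+(1-\kappa)\sum w(v_j).$$

We have ρ(v)=m₀(v)=0, ⟨v,v⟩=1/4, ρ(w)=L and m₀(v²)=−1/4. Proposition 6 gives

$$\partial_\eta\log Z_\eta=-\kappa N^2a+(\kappa-1)N+\gamma b^2/a+O\big(b^2/(aL)\big).$$

This is the claim, since ∂_η a=b² and ∂_η b=−ab.

*Proof for the pole.* A dot denotes ∂_η at fixed v. At fixed θ, the coordinate v moves with the affine velocity ψ₀=(v−pb)/a. So the derivative of U at fixed θ is f=U̇+ψ₀U′. This is N times a quadratic polynomial with bounded coefficients.

We have ∂_η log Z_η=−2κρ(f)−2κE_ην(f). Since ρ is a minimizer, ∂_η𝓔=2ρ(f). Write ψ=wφ for ψ_f. Equation (8) with F=1, Proposition 6 and (R) give

$$\begin{aligned}\partial_\eta\log Z_\eta={}&-\kappa\,\partial_\eta\mathcal E+(\kappa-1)\rho(w\phi')-\operatorname{tr}K_\psi\\&-\frac{(\kappa-1)^2}\kappa\big[m_0(w\phi')+m_0\otimes m_0(K_\psi)\big]+O(N/L^2),\end{aligned}\tag{13}$$

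where tr(h⊗h̃)=⟨h,h̃⟩. We now identify each term.

*Step 1: the continuity equation.* Identify ρ with its density H√(1−v²)/π, and let ψ̃=ρ^{-1}∫_{−1}^v ρ̇. Since ρ̇ has mass zero, ψ̃ is analytic near [−1,1] and vanishes at ±1. Its derivatives there are ψ̃′(±1)=(2/3)∂_η log H(±1). Put

$$\mathcal D=\tilde\psi'(1)+\tilde\psi'(-1)=\tfrac23\,\partial_\eta\log\big(H(1)H(-1)\big).$$

On [−1,1] we have ∫log|v−v′|ρ(dv′)=V+const. Differentiating in η gives Ξψ̃=V̇+const there. Also Ξψ₀=ψ₀V′+const. Since w/a² depends only on θ, we have V̇+ψ₀V′=f+const. Thus Ξ(ψ̃+ψ₀)=f+const. As Ξ₀ maps T_k′/k to T_k, the solution on [−1,1] is unique, and so ψ=ψ̃+ψ₀.

Now λ=log(πwρ/(Nabs)). Use the identities ρ̇=(ρψ̃)′, ẇ+ψ₀w′=2wȧ/a and ȧ/a−ḃ/b=ψ₀′. They give

$$\dot\lambda=w\phi'+\tilde\psi\lambda'.\tag{14}$$

Hence ∂_η𝒮=ρ(λ̇−ψ̃λ′)=ρ(wφ′).

*Step 2: the trace.* Let h_z=1/(z−v). Its Chebyshev series gives ⟨h_z,h_z⟩=1/(4(z²−1)²). Since K_{h_z}=h_z⊗h_z, partial fractions show that

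$$\operatorname{tr}K_\psi=\tfrac1{16}\big(\psi'(1)+\psi'(-1)-\psi(1)+\psi(-1)\big)$$

when ψ=h_z. Both sides vanish for affine ψ. Our ψ is an affine function plus two simple poles, so the formula holds for it. Hence tr K_ψ=𝒟/16.

*Step 3: the mean terms.* Let m̂(z)=m₀(h_z). On [−1,1] we have g_{h_z}=h_z/√(z²−1). Therefore

$$\hat m(z)=-\frac1{2\pi\sqrt{z^2-1}}\int_{-1}^1\frac{\lambda'(v)\sqrt{1-v^2}}{z-v}\,dv=\frac{\lambda'(z)}2+\frac{j(z)}{\sqrt{z^2-1}},$$

with j analytic near [−1,1]. The second equality holds because (1−v²)λ′ is analytic there. It follows that

$$\hat m^2=\lambda'\hat m+j^2/(z^2-1)-\lambda'^2/4 .$$

Multiply by ψ̃ and integrate around [−1,1]. The function λ′ has residue ½ at ±1, and ψ̃ vanishes at these points. Since m₀ annihilates constants,

$$m_0\otimes m_0(K_\psi)=\frac1{2\pi i}\oint\tilde\psi\,\hat m^2\,dz=m_0(\tilde\psi\lambda')-\mathcal D/16 .$$

By (14), the square bracket in (13) equals m₀(λ̇)−𝒟/16, which is −∂_η𝒫−𝒟/16.

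The total coefficient of 𝒟 in (13) is thus ((κ−1)²/κ−1)/16=γ/4. So (13) equals ∂_ηF_η+O(N/L²). ∎

## 6. Proofs of Theorems 2 and 3

### The solvable end

Let Π=∏_{j=0}^{N−1}Γ(1+jκ) and Π′=∏_{j=0}^{N−1}Γ(2+(N+j−1)κ). Stirling's formula and Euler–Maclaurin summation give, with errors O(1/N),

$$\log\Pi=\tfrac12N_*\log(\kappa N)-\tfrac34\kappa N^2+\tfrac12(\kappa-1)N+\tfrac N2\log2\pi+\tfrac\gamma3\log N+\chi,$$

$$\begin{aligned}\log\Pi'={}&\tfrac32N_*\log(\kappa N)-\tfrac94\kappa N^2+\tfrac32(\kappa-1)N+\tfrac N2\log2\pi\\&+\big(2N_*-(\kappa-1)N+\tfrac{13}{12}(\kappa+\kappa^{-1})-\tfrac94\big)\log2 .\end{aligned}$$

Suppose b≤N^{-3}. Then |log w|≤Cb(1+|v|). In the pole model, also U=Nv²+O(Nb(1+v²)). So by (2), Z_η is bounded above and below by Selberg integrals for the gap, and by rescaled Mehta integrals for the pole. Up to a factor 1+O(1/N),

$$Z_\eta=\begin{cases}(4b)^{N_*}(2\pi)^{-N}\,\Pi^3/\Pi'&\text{(gap)},\\ (bs)^{N_*}(2\pi)^{-N/2}(\kappa N)^{-N_*/2}\,\Pi&\text{(pole)}.\end{cases}$$

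In this range η=log(2/b)+O(b²). In the pole model we have, with errors O(1/N),

$$\mathcal E=N^2\big(\tfrac34-\log(bs)\big),\qquad\mathcal S=N\big(\tfrac12-\log(bs)\big),\qquad\mathcal P=0,\qquad \log H(\pm1)=\log 2N.$$

Comparing with (11) and (12), we find in both models

$$\log Z_\eta=F_\eta+O(1/N)\qquad\text{for }b\le N^{-3}.\tag{15}$$

### The functions 𝒮 and 𝒫

The zeros of M are (ξ₀+ξ₀^{-1})/2 and its conjugate, for some |ξ₀|<1. For v=Re ξ with |ξ|=1, we have λ(v)=Re Λ(ξ), where

$$\Lambda(\xi)=\text{const}+2\log\big((1-\xi_0\xi)(1-\bar\xi_0\xi)\big)+\log(1-\xi^2).$$

The Taylor coefficients of Λ are the Chebyshev coefficients λ_k. This gives

$$\mathcal S=N\operatorname{Re}\Lambda\big(e^{-\eta}(p+is)\big)-\frac L{2d}(\lambda_2+pb\lambda_1),\qquad\mathcal P=-\log\big(|1-\xi_0^2|^2(1-|\xi_0|^2)\big).\tag{16}$$

At b=1 we have λ(p)=0, so 𝒮→0 as η→0. By Step 1 of §5, ∂_η𝒮=2m₀(f)=O(N). Hence 𝒮=O(Nη). Also 𝒫=O(1) and H(±1)≍L. In both models, therefore,

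$$|F_\eta+\kappa\mathcal E|\le CL\log L\qquad\text{for }L\ge2,\ b\ge N^{-3}.\tag{17}$$

### The continuity argument

Fix N. Let η₁ correspond to b=N^{-3}, and let η₀ correspond to L=L₀, a large constant. By (15) we need only consider η₀≤η≤η₁. By (15) and (17), the inequality (H) holds strictly at η₁.

Suppose (H) holds on [η,η₁] for some η≥η₀. Integrating Proposition 8 from η₁ gives

$$\log Z_\eta-F_\eta=\begin{cases}O(1/L)&\text{(gap)},\\O(1/L+N^{-1}\log N)&\text{(pole)}.\end{cases}\tag{18}$$

The constants do not depend on L₀. By (17), if L₀ is large then (H) holds strictly at η. Since Z_η and 𝓔 are continuous in η, both (H) and (18) hold on all of [η₀,η₁].

This proves Theorem 3. Its last assertion follows from (F3). It also shows that Propositions 6 and 7 apply whenever L≥L₀ and b≥N^{-3}.

### The microscopic limit of the pole model

Let N→∞ with L fixed, so that a→0. Expanding (6) gives

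$$\mathcal E-2u_0\to L^2\big(\tfrac94-\tfrac92\tau^2-\tfrac34\tau^4\big),\qquad I(\rho)\to\tfrac34L^2(1+\tau^2)^2.\tag{19}$$

Also H(1)H(−1)→9L²/s⁶.

The number r from §1 satisfies

$$(1+r)^2=3(1+s)r,\qquad(1-r)^2=(3s-1)r,\qquad1-r^2=Jr.$$

Put t=p(1+r)/(1+s). At b=1, these relations give

$$2M=2v^2-3pv+1=|1-t\xi+r\xi^2|^2/(2r).$$

So ξ₀+ξ̄₀=t and |ξ₀|²=r. It follows that

$$\lambda_1=-2t,\qquad\lambda_2=(3s-1)r-1,\qquad\mathcal P=-\log\big(6sr(1-r)\big).\tag{20}$$

The function Λ depends smoothly on b=1−O(η²). Hence (16) gives

$$\frac{\mathcal S}L\to-\operatorname{Re}\,\xi\Lambda'(\xi)\Big|_{\xi=p+is}-\frac{\lambda_2+p\lambda_1}{2s^2}=\frac Js-3+\frac{1-(3s-1)r+2(1-s)(1+r)}{2s^2}=\sigma .$$

Substituting these limits into (12) and (18) proves Theorem 2. ∎

## 7. Proof of Theorem 1

It remains to find the tail. Let P_{L,τ} be the law of Sine_β tilted by exp(β(3τL²A−L³B)). Define

$$X_1=L\big(A-\tfrac12\tau(3+\tau^2)\big),\qquad X_2=L^2B-\frac{3L}{4s^4}.$$

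In the pole model, ρ(v)=Np(1−a)/b−Lpb/(2d) and ρ(w)=L(1−b²/4)/d. So the law of (X₁,X₂) under P_{L,τ} is the limit, as N→∞, of the law of (−ν(v)/s, ν(w)/s²).

Proposition 7 passes to this limit. The characteristic function of (X₁,X₂) satisfies (10), and the pair is asymptotically Gaussian as L→∞. Esseen's concentration inequality and (10) give

$$\sup_x P_{L,\tau}\big(3\tau L^2A-L^3B\in[x,x+1]\big)\le C/L.\tag{21}$$

Set L=3q/4 and

$$\mathcal M=L^{-1}Z(L,1)e^{-3\beta L^2}.$$

By Theorem 2, log 𝓜=−(27/32)βq²+O(q). By reflection symmetry, P(Q>q)=2P(Q>q, A>0). We split this event according to the value of A. Let K be a large constant.

### The main range: |A−2|≤K/L

Take τ=1 and put X=3X₁−X₂. Then A=2+X₁/L and B=3/L+X₂/L². We have the exact relations

$$3L^2A-L^3B=3L^2+LX,\qquad \{Q>q\}=\{LX>-\tfrac34X_1^2\}.$$

The variables X₁ and X₁−X are the limits of −√2 ν(T₁) and ν(T₂). By Proposition 7 and (20), they are asymptotically independent Gaussians. Their variances are 1/β, and their means are μ_j=(κ^{-1}−1)n_j for j=1,2. So the limiting density of (X,X₁) at (0,y) is

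$$\mathfrak p(y)=\frac\beta{2\pi}\exp\Big(-\frac\beta2\big[(y-\mu_1)^2+(y-\mu_2)^2\big]\Big).$$

Let F be integrable with compactly supported Fourier transform. Then

$$L\,E_{L,1}F(LX,X_1)=\frac1{4\pi^2}\int\hat F(k_1/L,k_2)\,E_{L,1}e^{i(k_1X+k_2X_1)}\,dk\longrightarrow\iint F(x,y)\,\mathfrak p(y)\,dx\,dy .$$

The convergence is dominated, by (10) with n=3, because |k|≤CL on the support. As in the usual proof of the local limit theorem, this implies that L times the law of (LX,X₁) converges vaguely to 𝔭(y)dx dy. The bound (21) controls large positive values of LX. Therefore

$$\begin{aligned}\frac{P(Q>q,\ |A-2|\le K/L)}{\mathcal M}&=L\,E_{L,1}\big[e^{-\beta LX};\ LX>-\tfrac34X_1^2,\ |X_1|\le K\big]\\&\longrightarrow\frac1\beta\int_{-K}^K\mathfrak p(y)e^{3\beta y^2/4}dy.\end{aligned}$$

As K→∞, the last expression tends to

$$\frac1{\sqrt{\pi\beta}}\exp\Big(\frac{(\kappa-1)^2}\kappa(n_1^2+4n_1n_2+n_2^2)\Big).\tag{22}$$

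### The rest of the range 1≤A≤4

Consider the window A∈[2+n/L, 2+(n+1)/L], where n is an integer. Define τ>0 by 2τ²=2+n/L, and put L′=L/τ. These values of τ stay in a compact subset of (0,√8). In this window, Q>q implies

$$3\tau L'^2A-L'^3B>\frac{3L^2}{4\tau^3}(4\tau^2A-A^2)\ge3\tau L^2-C.$$

Change measure to P_{L′,τ} and apply (21) on successive unit intervals. The window contributes at most CL^{-1}Z(L′,τ)e^{-3βτL²}.

By Theorem 2, the coefficient of βL² in the logarithm of this bound is

$$-\frac9{8\tau^2}+\frac94+\frac{3\tau^2}8-3\tau=-\frac32-\frac{3(\tau-1)^2(3+6\tau-\tau^2)}{8\tau^2}.$$

The lower-order terms differ from their values at τ=1 by O(1+|n|). So the window contributes at most C𝓜e^{-cn²+C|n|}. The sum over |n|≥K−1 is an arbitrarily small multiple of 𝓜 when K is large.

### The ranges 0<A<1 and A>4

By (4), U≥Φ+c₀. Apply Lemma 4 to −2κtΦ and let N→∞, using (5), (19) and Fatou's lemma. For fixed τ²<8 and all t,L′>0, we get

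$$\log E\,e^{t\beta(3\tau L'^2A-L'^3B)}\le\kappa L'^2\big[3t(\tau^2-1)+\tfrac34t^2(1+\tau^2)^2\big]+CtL'.$$

Suppose Q>q and A∈[x,1.1x], and choose L′=3τq/(2x). Then

$$3\tau L'^2A-L'^3B>L'^3(2xA-A^2)/q\ge0.99\cdot\tfrac94\tau^2L'q .$$

Put

$$D=\frac{0.99\,\tau^2-\tau(\tau^2-1)/x}{1+\tau^2}.$$

If D>0, Markov's inequality with tL′=3qD/(1+τ²) gives

$$P\big(Q>q,\ A\in[x,1.1x]\big)\le\exp\big(-\tfrac{27}8\beta D^2q^2+CDq\big).$$

For x≥4 take τ=3/2, which gives D≥0.54. For x≤1 take τ=3/4, which gives D≥0.35+0.21/x≥0.56. In both cases D exceeds 1/2 by a fixed amount. Summing over geometric windows shows that the ranges 0<A<1 and 4<A≤exp(q³) contribute o(𝓜).

Finally, A is standard Cauchy, as in [AW]. Indeed, the map z↦(i/N)Σ(e^{iθ_j}+z)/(e^{iθ_j}−z) sends the disc to the upper half-plane, the circle to the real line, 0 to i and 1 to A_N. Rotation invariance then shows that A_N is standard Cauchy in the CβE. So P(A>exp(q³))=o(𝓜).

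We conclude that P(Q>q) is asymptotic to 2𝓜 times (22). Inserting Theorem 2 with τ=1 and L=3q/4 gives Theorem 1. ∎
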